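# Nonsingular Bernoulli actions up to orbit equivalence: Poisson flows and finite alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kosloff and Soo constructed Bernoulli shifts of type III$_\lambda$ on infinite alphabets. We determine exactly which orbit equivalence classes contain a Bernoulli shift: the associated flows of ergodic nonsingular Bernoulli shifts are precisely the Poisson flows. On a finite alphabet only the types II$_1$ and III$_1$ occur, with no assumption on the marginals. This answers two questions of Kosloff and Soo. Both results hold for all infinite finitely generated amenable groups and all non-torsion abelian groups. We also show that the class of Poisson flows lies strictly between the ITPFI$_2$ flows and the infinitely divisible flows.

## 1. Introduction

Let $G$ be a countable group and let $(\mu_h)_{h\in G}$ be equivalent probability measures on a standard Borel space $X_0$, the *alphabet*. The Bernoulli action is
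$$G\curvearrowright (X,\mu)=\prod_{h\in G}(X_0,\mu_h),\qquad (gx)_h=x_{g^{-1}h}.$$
We always assume that the action is nonsingular and that $\mu$ is nonatomic. For amenable $G$, ergodic actions are classified up to orbit equivalence by their type and Krieger's associated flow.

The *tail boundary flow* of a sequence of probability measures on $\mathbb R$ is the translation action on the tail boundary of the random walk with these step distributions [CW]. It is a *Poisson flow* if the steps can be chosen to be compound Poisson laws
$$\mathcal E(\eta_n)=e^{-\eta_n(\mathbb R)}\sum_{k\ge0}\eta_n^{*k}/k!,$$
with $\eta_n$ finite measures. It has *positive type* if the $\eta_n$ can be chosen on $(0,\infty)$. The Poisson flows of positive type are the flows of weights of ITPFI$_2$ factors [BV2, Theorem 3.9].

### Previously known results

- Kosloff and Soo [KS] constructed Bernoulli actions of type III$_\lambda$, $0<\lambda<1$, on infinite alphabets for every infinite amenable group. They asked whether finitely many symbols suffice for $\mathbb Z$ (Question 1). They also asked which types occur on $\{0,1\}^{\mathbb Z}$ when $\mu_n(0)\to0$ (Question 2).
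- Berendschot and Vaes obtained the types II$_\infty$ and III$_0$ in [BV1]. In [BV2, Theorem B] they proved that, for every infinite amenable group, every Poisson flow is the associated flow of a weakly mixing Bernoulli action on a countable alphabet.
- In the other direction, [BV2, Theorem A] shows that for $G=\mathbb Z$ the associated flow must be infinitely divisible. That paper also gives criteria for the type of a shift. It suggests that the ITPFI$_2$, Poisson and infinitely divisible classes might all coincide.
- For shifts on a finite alphabet with marginals bounded away from zero, only II$_1$ and III$_1$ occur. This is due to Björklund, Kosloff and Vaes [BKV] for two symbols and to Avraham-Re'em [AR] in general.
- For non-torsion abelian groups, two symbols and $\mu_h(0)\to0$, [BKV, Theorem B] gives type III and leaves the subtype open. Type III$_1$ does occur for $\mathbb Z$ [BV1, Theorem E].

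### New results

Call a countable amenable group *admissible* if it is not locally finite and it either is virtually abelian or contains a finitely generated subgroup of at least cubic growth. Every non-torsion abelian group is admissible. By Gromov's polynomial growth theorem, so is every infinite finitely generated amenable group.

**Theorem A.** *Let $G$ be admissible. A flow is the associated flow of an ergodic Bernoulli action of $G$ if and only if it is a Poisson flow.*

The "if" part is [BV2, Theorem B]. The "only if" part is new, also for $\mathbb Z$. By [CW], it follows that every ergodic Bernoulli action of $G$ is orbit equivalent to a product odometer.

**Theorem B.** *Let $G$ be admissible and $X_0$ finite. For an ergodic Bernoulli action of $G$, either $\mu\sim\nu^G$ for some probability measure $\nu$, or the action is of type III$_1$.*

So for $0\le\lambda<1$, an alphabet carries a Bernoulli action of type III$_\lambda$ if and only if it is infinite. The answer to Question 1 of [KS] is therefore negative for all $\lambda<1$. The answer to Question 2, and to the case left open in [BKV, Theorem B], is "only III$_1$".

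Both theorems follow from a structure theorem. It says that, outside type III$_1$, every Bernoulli action has the general shape of the Kosloff–Soo examples.

**Theorem C.** *Let $G$ be admissible, and let the Bernoulli action be ergodic and not of type III$_1$. Then there are a probability measure $\nu\sim\mu_e$ and positive functions $w_h\in L^1(\nu)$, with $Z_h=\int w_h\,d\nu\to1$ as $h\to\infty$, such that:*

1. *$\mu\sim\prod_h Z_h^{-1}w_h\nu$;*
2. *for a.e. $y\in X_0$, we have $w_h(y)=1$ for all but finitely many $h$;*
3. *$\sum_h\int_{\{w_{gh}\ne w_h\}}(w_h+w_{gh})\,d\nu<\infty$ for every $g\in G$.*

*The associated flow is the tail boundary flow of $(\mathcal E(\eta_h))_{h\in G}$, where $\eta_h$ is the image of $Z_h^{-1}w_h\nu|_{\{w_h\neq1\}}$ under $-\log w_h$.*

Finally, the coincidences suggested in [BV2] fail. In particular, Theorem A is strictly stronger than infinite divisibility.

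**Theorem D.**

1. *There is an infinitely divisible tail boundary flow that is not a Poisson flow.*
2. *There is a Poisson flow that is not of positive type. Hence the crossed product of some Bernoulli shift is not ITPFI$_2$.*

Theorem B is false for infinite locally finite groups [BKV]. We do not treat the other non-admissible amenable groups. All their finitely generated subgroups are virtually $\mathbb Z^d$ with $d\le2$.

## 2. Conventions

We write $h\to\infty$ when $h$ leaves every finite set. The letters $c,C$ denote positive constants.

Fix a probability measure $m\sim\mu_e$. Put $f_h=d\mu_h/dm\in(0,\infty)$ and $\varphi_{hk}=\log(f_k/f_h)$. By Kakutani's theorem, nonsingularity means that
$$\sum_h\|\sqrt{f_{gh}}-\sqrt{f_h}\|_2^2<\infty\qquad(g\in G).\tag{1}$$
Kakutani's theorem also gives the following. If $a_h>0$ and $\sum_h\|\sqrt{a_h}-c_h\sqrt{f_h}\|_2^2<\infty$ with $c_h\to1$, then the normalized $a_h$ define a product measure equivalent to $\mu$.

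Put
$$\omega(g,x)=\frac{d\mu\circ g}{d\mu}(x)=\prod_h \frac{f_{gh}(x_h)}{f_h(x_h)}.$$
The Maharam extension $g(x,t)=(gx,t+\log\omega(g,x))$ preserves $\tilde\mu=\mu\otimes e^{-t}dt$. The associated flow is the translation action of $\mathbb R$ on $\mathcal A=L^\infty(X\times\mathbb R)^G$.

**Standing assumptions in Sections 3–6.** The group $G$ is amenable and not locally finite, the action has finitely many ergodic components, and $\mathbb R$ acts nontrivially on $\mathcal A$.

These assumptions depend only on the measure class, and they pass to subgroups of finite index. They imply that
$$\text{for a.e. }x,\quad \omega(g,x)\ge1\text{ for infinitely many }g.\tag{2}$$
Indeed, where (2) fails, the points $gx$ that maximize $\omega(g,x)$ form a finite nonempty set depending only on the orbit. This gives a Borel transversal, which cannot exist on a nonatomic ergodic component.

The transposition $\sigma_{hk}$ of two coordinates has logarithmic Radon–Nikodym derivative
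$$L_{hk}(x)=\varphi_{hk}(x_h)-\varphi_{hk}(x_k).$$
It acts on $X\times\mathbb R$ by $(x,t)\mapsto(\sigma_{hk}x,t+L_{hk}(x))$. We call $\mathcal A$ *symmetric* if its elements are invariant under all $\sigma_{hk}$. This property also depends only on the measure class.

Given functions $\xi_h:X_0\to\mathbb R$, let $\mathcal T(\xi)$ consist of the $F\in L^\infty(X\times\mathbb R)$ that, for every finite $B\subset G$, depend only on $t+\sum_{h\in B}\xi_h(x_h)$ and $x_{G\setminus B}$. For such $F$,
$$\mathbb E[F\mid t,x_B]=H_B\Big(t+\sum_{h\in B}\xi_h(x_h)\Big)\tag{3}$$
for some function $H_B$, and these conditional expectations converge to $F$ as $B\uparrow G$. Thus $\mathcal T(\xi)$ is the tail boundary of the walk with steps $\xi_h(x_h)$.

Tail boundary flows are unchanged by translating steps, by reordering them, and by grouping them into finite blocks. They are also unchanged by perturbations that are summable in total variation. See [CW] and [BV2, Section 3.1].

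## 3. A Hopf argument

This section adapts the method of [BKV], which builds on ideas of Kosloff and Danilenko. Put $P(x,t)=\min(1,e^{2t})$. The measure $\rho=P\tilde\mu$ is finite, and by (2) we have $\sum_gP(gz)=\infty$ a.e.

**Lemma 1.** *Let $z=(x,t)$ and $z'=(x',t')$ be random points whose laws are absolutely continuous with respect to $\tilde\mu$, and such that $x,x'$ differ in finitely many coordinates. Let $\Delta_g$ be the difference of the real coordinates of $gz'$ and $gz$. Suppose that almost surely, for all $\varepsilon>0$,*
$$\sum_{g:\,|\Delta_g|>\varepsilon}\big(P(gz)+P(gz')\big)<\infty .$$
*Then $F(z)=F(z')$ almost surely for every $F\in\mathcal A$.*

*Proof.* For a left Følner sequence $(K_n)$, define
$$\Theta_nF(z)=\frac1{|K_n|}\sum_{k\in K_n}\frac{\sum_{g\in K_nk^{-1}}P(gz)F(gz)}{\sum_{g\in K_nk^{-1}}P(gz)}.$$
Substituting $z=kw$ in the $k$-th term and summing over $k$ gives $\int\Theta_nF\,d\rho=\int F\,d\rho$. So $\Theta_n$ is a positive contraction of $L^1(\rho)$. It fixes $\mathcal A$ pointwise.

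Let $q$ be a bounded function that depends on finitely many coordinates of $x$ and is uniformly continuous in $t$, uniformly in $x$. Such functions are dense in $L^1(\rho)$.

Fix $\varepsilon>0$. Outside a set of $g$ of finite total weight, the weights $P(gz)$ and $P(gz')$ agree within a factor $e^{2\varepsilon}$, and $q(gz)$ and $q(gz')$ agree within the modulus of continuity of $q$ at $\varepsilon$. Any fixed finite set lies in $K_nk^{-1}$ for a proportion of $k\in K_n$ tending to $1$. So the denominators are arbitrarily large for most $k$. Since $\varepsilon$ is arbitrary, $\Theta_nq(z)-\Theta_nq(z')\to0$ almost surely.

For $F\in\mathcal A$ we have $\|F-\Theta_nq\|_{L^1(\rho)}\le\|F-q\|_{L^1(\rho)}$ for all $n$. Let $q\to F$ and use absolute continuity of the two laws. ∎

**Corollary 2.**

*(a) If $G$ is abelian, then $\mathcal A$ is symmetric.*

*(b) If $f_h\to1$ a.e., then $\mathcal A\subset\mathcal T(-\log f)$. In particular, $\mathcal A$ is symmetric.*

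*Proof.* Let $z$ have law proportional to $\rho$.

(a) Take $z'=\sigma_{hk}z$, so that $\Delta_g=L_{gh,gk}(gx)$. By invariance of $\tilde\mu$,
$$\int\sum_{g:|\Delta_g|>\varepsilon}P(gz)\,d\tilde\mu=\sum_g\rho\big(|L_{gh,gk}|>\varepsilon\big)\le C_\varepsilon\sum_g\|\sqrt{f_{gh}}-\sqrt{f_{gk}}\|_2^2 .$$
This is finite by (1) and commutativity. The same holds with $z$ and $z'$ exchanged, so Lemma 1 applies.

(b) Obtain $x'$ by independently resampling the coordinates in a finite set $B$. Choose $t'$ so that $t-\sum_{h\in B}\log f_h(x_h)$ is unchanged. Then
$$\Delta_g=\sum_{h\in B}\log\frac{f_{gh}(x'_h)}{f_{gh}(x_h)}\longrightarrow0,$$
and Lemma 1 gives the inclusion. For $h,k\in B$, the map $\sigma_{hk}$ preserves both $t-\sum_{j\in B}\log f_j(x_j)$ and $x_{G\setminus B}$. This gives symmetry. ∎

## 4. An energy estimate

**Lemma 3.** *Let $x$ have law $\mu$, let $F\in L^\infty(X\times\mathbb R)$, and let $B_n\uparrow G$ be finite sets. Suppose that $x^n$ has law $\mu$ and agrees with $x$ on $B_n$, that $Y_n$ is independent of $x_{B_n}$, and that almost surely*
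$$F(x^n,t+Y_n)=F(x,t)\quad\text{for a.e. }t.$$
*Then $F$ is invariant under translation by each point in the support of any weak limit of the laws $\pi_n$ of $Y_n$.*

*Proof.* Fix a bounded interval $I$ and $R>0$. Put $F_n=\mathbb E[F\mid t,x_{B_n}]$ and
$$\varepsilon_n=\|F-F_n\|_{L^1(X\times(I+[-R,R]))}\to0.$$
Let $d(s)=\|F(\cdot,\cdot+s)-F\|_{L^1(X\times I)}$, and define $d_n$ in the same way from $F_n$. The hypotheses give $\int_{[-R,R]}d_n\,d\pi_n\le2\varepsilon_n$. Also $|d-d_n|\le2\varepsilon_n$ on $[-R,R]$. Since $d$ is continuous, it vanishes on the support of any weak limit. ∎

This proof applies to any countable product of probability spaces.

Put $N_{hk}=\{y:|\varphi_{hk}(y)|\le\kappa\}$, with $\kappa$ as in the next proposition.

**Proposition 4.** *Suppose $\mathcal A$ is symmetric. There is $\kappa\in(0,1]$, depending only on the flow, with the following property. Let $(M_y)_{y\in X_0}$ be a Borel family of graphs on $G$ of degree at most $2$, such that $y\in N_{hk}$ whenever $hk\in M_y$. Then*
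$$\sum_{h,k}\int_{\{y:\,hk\in M_y\}}\int_{N_{hk}}\big(\varphi_{hk}(y)-\varphi_{hk}(y')\big)^2\,d\mu_h(y')\,d\mu_h(y)<\infty.\tag{4}$$

*Proof.* The translations acting trivially on $\mathcal A$ form a proper closed subgroup of $\mathbb R$. Choose $\theta_0>0$ so that this subgroup lies in $(2\pi/\theta_0)\mathbb Z$. Choose $\kappa\le1$ with $2\kappa\theta_0\le1$.

For a pair $e=\{h,k\}$, let
$$E_e=\{x:\ x_h,x_k\in N_{hk},\ e\in M_{x_h}\cup M_{x_k}\}.$$
This set is $\sigma_e$-invariant, and $|L_e|\le2\kappa$ on it. Moreover,
$$\sum_k\mu(E_{hk}\mid x_h)\le2+\sum_k\mu_k\{y:hk\in M_y\}\le2+2\exp(\kappa)\le8.\tag{5}$$
Put $r_e=1_{E_e}\min(1,\exp L_e)$. The measure $r_e\mu$ is $\sigma_e$-invariant. To prove (4), it suffices to show that $\sum_e\mathbb E[r_eL_e^2]<\infty$.

Suppose this sum is infinite. By (5), the pairs meeting a given finite set $B$ contribute a finite amount. So there are finite families $\mathcal F$ of pairs disjoint from $B$ for which
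$$V=\sum_{e\in\mathcal F}\mathbb E[r_eL_e^2]$$
is arbitrarily large.

Start from $x(0)\sim\mu$ and run the Markov jump process that applies $\sigma_e$ at rate $r_e/V$, for $e\in\mathcal F$. This process is reversible, so $x(s)\sim\mu$ for all $s$. Let $Y(s)$ be the sum of the increments $L_e$ over the jumps up to time $s$. For $\theta\in\mathbb R$ put
$$\psi_e=r_e\big(\exp(i\theta L_e)-1\big),\qquad\Psi=V^{-1}\sum_{e\in\mathcal F}\psi_e .$$
Since $L_e\circ\sigma_e=-L_e$, we have $\mathbb E\Psi=-\beta(\theta)$, where
$$\beta(\theta)=V^{-1}\sum_{e\in\mathcal F}\mathbb E[r_e(1-\cos\theta L_e)].$$
Thus $0\le\beta(\theta)\le\theta^2/2$ and $\beta(\theta_0)\ge\theta_0^2/3$.

Given $x_h$, the variables $\psi_{hk}$ are independent. The Efron–Stein inequality, followed by Cauchy–Schwarz and (5), gives
$$\operatorname{Var}\Psi\le V^{-2}\sum_h\mathbb E\Big|\sum_{e\ni h}\psi_e\Big|^2\le 9V^{-2}\sum_h\sum_{e\ni h}\mathbb E|\psi_e|^2\le\frac{18\theta^2}V .$$
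We also have $\frac d{ds}\mathbb E\exp(i\theta Y(s))=\mathbb E[\exp(i\theta Y(s))\Psi(x(s))]$. Therefore
$$\big|\mathbb E\exp(i\theta Y(1))-\exp(-\beta(\theta))\big|\le5|\theta|V^{-1/2}.$$

Now let $B\uparrow G$ and $V\to\infty$. The characteristic functions of $Y(1)$ are equicontinuous at $0$, so their laws are tight. Any limit law $\pi_\infty$ satisfies $|\hat\pi_\infty(\theta_0)|\le\exp(-\theta_0^2/3)<1$.

On the other hand, $Y(1)$ is independent of $x_B(0)$. Symmetry gives $F(x(1),t+Y(1))=F(x(0),t)$ for all $F\in\mathcal A$. By Lemma 3, $\pi_\infty$ is supported on $(2\pi/\theta_0)\mathbb Z$, so $\hat\pi_\infty(\theta_0)=1$. This is a contradiction. ∎

## 5. A normal form

Fix a finite symmetric set $S$ generating an infinite subgroup of $G$. The graph on $G$ with edges $\{h,sh\}$, $s\in S$, is locally finite, and all its components are infinite.

**Proposition 5.** *Suppose $\mathcal A$ is symmetric and $f_h\to v$ in $L^1(m)$. There are positive functions $w_h\to v$ in $L^1(m)$, with $Z_h=\int w_h\,dm\in[\frac12,2]$, such that:*

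*(i) $\mu\sim\prod_hZ_h^{-1}w_hm$;*

*(ii) for all $h,k$,*
$$\int_{\{w_h\ne w_k\}}(w_h+w_k)\,dm\le C\,\big\|\sqrt{w_h/Z_h}-\sqrt{w_k/Z_k}\big\|_2^2;$$

*(iii) for a.e. $y$ with $v(y)>0$, we have $w_h(y)=v(y)$ for all but finitely many $h$.*

*Proof.* Write $\nu=vm$.

**Step 1: making the densities proportional to $v$ on large sets.** Choose an injection $h\mapsto k(h)\ne h$ with $\sum_h\|f_{k(h)}-v\|_1<\infty$. Put $N_h=N_{h,k(h)}$. Let $c_h$ be the $\mu_h$-average of $\varphi_{h,k(h)}$ over $N_h$, or $0$ if $N_h$ is null. Since $\|f_h-f_{k(h)}\|_1\to0$, we have $\mu_h(N_h)\to1$, $\nu(N_h)\to1$ and $c_h\to0$.

Apply (4) to the graphs $M_y=\{\{h,k(h)\}:y\in N_h\}$. This gives
$$\sum_h\int_{N_h}(\varphi_{h,k(h)}-c_h)^2\,d\mu_h<\infty.$$
Define $a_h=v$ on $D_h=N_h\cap\{v>0\}$, and $a_h=e^{c_h}f_h$ elsewhere. Then $\sum_h\|\sqrt{a_h}-e^{c_h/2}\sqrt{f_h}\|_2^2<\infty$.

After replacing finitely many pairs $(a_h,D_h)$ by one with a sufficiently distant index, we have
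$$\Big|\log\int a_h\,dm\Big|\le\kappa/4,\qquad \nu(D_h)\ge9/10\qquad\text{for all }h.$$
Replace $\mu$ by the equivalent product measure defined by the normalized $a_h$.

**Step 2: a bound for matchings.** Call a pair $hk$ *$y$-short* if $|\log a_h(y)-\log a_k(y)|\le\kappa/2$.

The function $\varphi_{hk}-\log(a_k/a_h)$ is a constant of modulus at most $\kappa/2$. So $y\in N_{hk}$ for every $y$-short pair, and $D_h\cap D_k\subset N_{hk}$. Also $\mu_h(D_h\cap D_k)\ge1/2$. Restrict $y'$ in (4) to $D_h\cap D_k$. For every Borel family of matchings $M_y$ by $y$-short pairs, we obtain
$$\int\sum_{hk\in M_y}\big(\sqrt{a_h(y)}-\sqrt{a_k(y)}\big)^2\,dm(y)<\infty .$$

Let $W(y)$ be the supremum of the inner sum over finite matchings by $y$-short pairs. We can choose $M_y$, Borel in $y$, with sum at least $W(y)/2$:

- If $W(y)<\infty$, take the first suitable finite matching in a fixed enumeration.
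- If $W(y)=\infty$, successively take vertex-disjoint finite matchings of sum at least $1$. This is possible because deleting finitely many vertices leaves the supremum infinite.

Hence $W\in L^1(m)$.

**Step 3: separating the values.** Put $\delta=\kappa/12$ and fix $y$. Partition $G$ into bins
$$I_\ell=\{h:3\delta\ell\le\log a_h(y)<3\delta(\ell+1)\},\qquad\ell\in\mathbb Z.$$
Each nonempty bin has a *centre* $s_\ell\in[e^{3\delta\ell},e^{3\delta(\ell+1)}]$ such that
$$\sum_\ell\sum_{h\in I_\ell}\big(\sqrt{a_h(y)}-\sqrt{s_\ell}\big)^2\le W(y).$$
For a finite bin, take a median and match the lower half of the bin with the upper half. For an infinite bin, take the lower limit of the medians along a fixed exhaustion and use Fatou's lemma.

Call two bins *linked* if the logarithms of their centres differ by less than $\delta$. Linked bins are consecutive, and each bin is linked to at most one other. For each linked pair, choose an injection $\iota$ from one bin into the other, and give the first bin the centre of the second. All these choices can be made Borel in $y$, using an enumeration of $G$.

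Let $w_h(y)$ be the centre now assigned to $h$. The pairs $\{h,\iota(h)\}$ form a matching by $y$-short pairs, so
$$\sum_h\big(\sqrt{a_h(y)}-\sqrt{w_h(y)}\big)^2\le5W(y).$$
This proves (i) and $w_h\to v$ in $L^1$. By construction,
$$w_h(y)\neq w_k(y)\ \Longrightarrow\ |\log w_h(y)-\log w_k(y)|\ge\delta .\tag{6}$$
Replacing finitely many $w_h$ by a single distant one, we arrange that $|\log Z_h|\le\delta/4$ for all $h$. On $\{w_h\ne w_k\}$, the logarithms of the normalized densities then differ by at least $\delta/2$. This proves (ii).

**Step 4: proof of (iii).** By (ii) and (1), the function
$$J=\sum_{s\in S}\sum_h(w_h+w_{sh})1_{\{w_h\ne w_{sh}\}}\tag{7}$$
is integrable. Along a subsequence, $w_h\to v$ a.e. By (6), for $\nu$-a.e. $y$ the number $v(y)$ is therefore one of the values $w_h(y)$. Using (6) again, together with $L^1$ convergence, we get $\nu(w_h\ne v)\to0$.

For $\nu$-a.e. $y$, the set $V_y=\{h:w_h(y)\ne v(y)\}$ has finitely many boundary edges, since each contributes at least $v(y)$ to $J(y)$. If $V_y$ is infinite, it therefore contains an infinite component $\Gamma$ of the complement of some finite set. There are countably many such $\Gamma$, and for each of them
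$$\nu\{y:\Gamma\subset V_y\}\le\inf_{h\in\Gamma}\nu(w_h\ne v)=0 .$$
So $V_y$ is finite for $\nu$-a.e. $y$. ∎

## 6. The marginals converge to an equivalent measure

In Lemmas 6 and 7, $G$ is abelian and $\gamma\in G$ has infinite order. By Corollary 2(a), $\mathcal A$ is symmetric.

**Lemma 6.** *The densities $f_h$ converge in $L^1(m)$ as $h\to\infty$.*

*Proof.* A *segment* is a set $\{h,\gamma h,\dots,\gamma^nh\}$. We first show that the $L^1$-diameter of $\{f_h:h\in I\}$ is uniformly small for segments $I$ that avoid a large finite set.

Suppose not. Since $\|f_{\gamma h}-f_h\|_1\to0$, for every small $\varepsilon$ there are infinitely many disjoint segments $I_i$ of diameter at most $4\varepsilon$ whose endpoints $h_i,k_i$ satisfy $\|f_{h_i}-f_{k_i}\|_1\ge\varepsilon$. Take $\varepsilon$ so small that
$$\mu_h(|\varphi_{hk}|\le\kappa/4)\ge1/2\qquad(h,k\in I_i).$$

Put $f_i^*=\max_{h\in I_i}f_h$. Let $O_i$ be the set of $y$ for which $\log f_h(y)$ oscillates by more than $\kappa$ on $I_i$. For $y\in O_i$, start at a maximizer $h$ and walk towards a minimizer. Stop at the first $k$ with $\varphi_{hk}(y)<-\kappa/2$. There are two cases.

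- If $\varphi_{hk}(y)\ge-\kappa$, put $hk$ in $M_y$. The corresponding inner integral in (4) is at least $\kappa^2/32$.
- Otherwise, the last step $k^-\to k$ satisfies $(\sqrt{f_{k^-}(y)}-\sqrt{f_k(y)})^2\ge cf_i^*(y)$.

Using (4) in the first case and (1) in the second, we get $\sum_i\int_{O_i}f_i^*\,dm<\infty$. So the measure of $N_i:=N_{h_ik_i}$ tends to $1$ under both $\mu_{h_i}$ and $\mu_{k_i}$.

Now apply (4) with $M_y=\{h_ik_i:y\in N_i\}$. It gives constants $c_i\in[-\kappa,\kappa]$ with $\int_{N_i}(\varphi_{h_ik_i}-c_i)^2d\mu_{h_i}\to0$. Since
$$\int_{N_i}\exp(\varphi_{h_ik_i})\,d\mu_{h_i}=\mu_{k_i}(N_i)\to1,$$
we have $c_i\to0$. Thus $\|f_{h_i}-f_{k_i}\|_1\to0$, a contradiction.

It follows that the limits $v_\pm=\lim_{n\to\pm\infty}f_{\gamma^nh}$ exist. They do not depend on $h$, by (1). It also follows that the distance from $f_h$ to $\{v_+,v_-\}$ tends to $0$.

Suppose $v_+\ne v_-$. Then $\langle\gamma\rangle$ has finite index, since otherwise some whole coset avoids any given finite set. For $g=\gamma^nr$, with $r$ in a finite transversal and $|n|$ large, the sum in (1) is at least $c|n|$. As in [VW],
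$$\sum_g\int\sqrt{\omega(g,x)}\,d\mu\le\sum_g\exp\Big(-\tfrac12\sum_h\|\sqrt{f_{gh}}-\sqrt{f_h}\|_2^2\Big)<\infty .$$
This contradicts (2). ∎

**Lemma 7.** *The limit $v$ in Lemma 6 is positive $m$-a.e.*

*Proof.* We may assume that $f_h=w_h/Z_h$ as in Proposition 5. Suppose $X_1=\{v=0\}$ has positive measure. Put
$$p_h=\int_{X_1}w_h\,dm\in(0,2],\qquad D(g)=\sum_h|p_{gh}-p_h| .$$
Then $p_h\to0$, and $D$ is subadditive. By Proposition 5(ii), $D(g)\le C\sum_h\|\sqrt{f_{gh}}-\sqrt{f_h}\|_2^2$.

Fix distinct $h_1,\dots,h_{10}\in G$. The set $A=\{x:x_{h_i}\in X_1\text{ for all }i\}$ has positive measure. Factor the following integral over the coordinates, and use Cauchy–Schwarz in the ten chosen ones. For some $c\in(0,1]$,
$$\int_A\sqrt{\omega(g,x)}\,d\mu\le Ce^{-cD(g)}\prod_{i}p_{gh_i}^{1/2}\le C'\sum_ip_{gh_i}^5e^{-cD(gh_i)} .$$
So we contradict (2) once we prove that
$$\sum_gp_g^5e^{-cD(g)}<\infty.\tag{8}$$

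For finite $U\subset G$, let $d_U(g)=\#\{h\in U:gh\notin U\}$. Note that $d_U(g)=d_U(g^{-1})$. We claim that
$$\#\{g\in U:d_U(g)\le n\}\le2(n+1)^2d_U(\gamma)\qquad(n\ge0).\tag{9}$$
Order each coset of $\langle\gamma\rangle$ by the exponent of $\gamma$. The set $U$ meets at most $d_U(\gamma)$ cosets. If every coset contains at most $n$ points of $U$, then (9) is immediate.

Otherwise, let $T$ consist of the top $n+1$ points of $U$ in one coset. If $d_U(g)\le n$, then $gh\in U$ for some $h\in T$. Consider the points $h'\in U$ above $gh$ in its coset. At most $n$ of them have $g^{-1}h'\notin U$. At most $n$ have $g^{-1}h'\in U$, because $g^{-1}h'$ lies above $h$. So $gh$ is among the top $2n+1$ points of $U$ in its coset. There are thus at most $(n+1)(2n+1)d_U(\gamma)$ possible pairs $(h,gh)$, and this proves (9).

For $0<\varepsilon\le1$, summing (9) gives
$$\sum_{g\in U}e^{-\varepsilon d_U(g)}\le C\varepsilon^{-3}d_U(\gamma).$$
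The sets $U_u=\{h:p_h>u\}$, $u>0$, are finite, and $\int_0^\infty d_{U_u}(g)\,du\le D(g)$. For $0<s\le1$, Jensen's inequality gives
$$\sum_{g:\,p_g>s}e^{-cD(g)}\le\frac1s\int_0^s\sum_{g\in U_u}e^{-cs\,d_{U_u}(g)}\,du\le Cs^{-4}D(\gamma).$$
Hence the $g$ with $s<p_g\le2s$ contribute $O(s)$ to (8). Summing over $s=2^{-j}$, $j\ge0$, proves (8). ∎

**Proposition 8.** *If $G$ is admissible, there is $v>0$ such that $f_h\to v$ both in $L^1(m)$ and a.e.*

*Proof.* **Abelian groups.** By Lemmas 6 and 7 and Proposition 5, $w_h/Z_h\to v>0$ a.e. and in $L^1$. Equivalence of the two product measures gives $\sum_h(\sqrt{f_h}-\sqrt{w_h/Z_h})^2<\infty$ a.e. So $f_h\to v$ a.e. as well.

**Virtually abelian groups.** Write $G=\bigsqcup_{i=1}^rHh_i$ with $H$ normal and abelian. The action of $H$ is Bernoulli with alphabet $X_0^r$ and densities $\bigotimes_if_{ah_i}$, $a\in H$. By the abelian case, these converge a.e. and in $L^1$ to a positive density.

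Taking marginals gives $f_{ah_i}\to v_i>0$ in $L^1$, and the limit density is $\bigotimes_iv_i$. Fixing generic values of the other coordinates, we find scalars $\lambda_a$ with $\lambda_af_{ah_i}\to v_i$ a.e. Convergence of $f_{ah_i}$ in measure forces $\lambda_a\to1$. Finally, (1) with $g=h_jh_i^{-1}$ gives $v_i=v_j$.

**Groups with a subgroup of at least cubic growth.** Let $H$ be a finitely generated amenable group of at least cubic growth. We use two standard facts about its Cayley graph.

- The first $\ell^2$-Betti number of $H$ vanishes [CG]. Equivalently, every square-summable gradient $\nabla\phi$ is an $\ell^2$-limit of gradients of finitely supported functions.
- Finitely supported functions satisfy the Sobolev inequality $\|\phi\|_6\le C\|\nabla\phi\|_2$ [VSC].

Together they show that if $\nabla\phi\in\ell^2$, then $\|\phi-b\|_6\le C\|\nabla\phi\|_2$ for some constant $b$.

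Take such a subgroup $H\subset G$, with finite generating set $S_H$. By (1), for a.e. $y$ we can apply the above to $\phi(h)=\sqrt{f_h(y)}$ on every coset $Hk$. The constants on $H$ and on $Hk$ agree, as one sees by applying the same statement to $\langle H,k\rangle$. Call their common value $\sqrt{v(y)}$. Summing over cosets,
$$\Big(\sum_h|\sqrt{f_h}-\sqrt v|^6\Big)^{1/3}\le C\sum_{s\in S_H}\sum_h(\sqrt{f_{sh}}-\sqrt{f_h})^2\in L^1(m).$$
So $f_h\to v$ a.e., and also in $L^1$ by dominated convergence.

On $\{v=0\}$ we have $\sum_hf_h^3<\infty$ a.e. For distinct $h_1,h_2,h_3\in G$,
$$\mathbb E\Big[\sum_g\omega(g,x)\,\Big|\,x_{h_1},x_{h_2},x_{h_3}\Big]=\sum_g\prod_{i=1}^3\frac{f_{gh_i}(x_{h_i})}{f_{h_i}(x_{h_i})}.$$
By Hölder's inequality, this is a.e. finite when all three coordinates lie in $\{v=0\}$. By (2), the set $\{v=0\}$ is therefore null. ∎

## 7. Proofs of Theorems A, B and C

We need a multivariate Poisson approximation of the kind proved by Roos [R]. We include a proof.

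**Lemma 9.** *Let $\lambda_1,\dots,\lambda_n\le\zeta$ be measures on a standard Borel space $Y$, with $s=\zeta(Y)<1$. Let $Q$ be the law of the superposition of $n$ independent point processes, where the $i$-th has at most one point and has intensity $\lambda_i$. Let $\Pi$ be the law of the Poisson process with intensity $\Lambda=\sum_i\lambda_i$. Then*
$$\|Q-\Pi\|_1\le\sqrt{s/(1-s)}.$$

*Proof.* By passing to an increasing generating sequence of finite partitions, we may assume that $Y=\{1,\dots,d\}$ and that every $\Lambda_r>0$. For $k\in\mathbb N^d$ and $z\in\mathbb C^d$, put
$$e_k(z)=\prod_r\exp(-\sqrt{\Lambda_r}z_r)\big(1+z_r/\sqrt{\Lambda_r}\big)^{k_r}.$$
Equip $\mathbb C^d$ with the Gaussian measure $\pi^{-d}\exp(-|z|^2)\,dz$. Translating $z_r$ by $\sqrt{\Lambda_r}$ shows that the $e_k$ are orthogonal and that $\|e_k\|_2^2=1/\Pi(k)$. Moreover,
$$\sum_kQ(k)e_k=\prod_i(1+u_i)\exp(-u_i),\qquad u_i(z)=\sum_r\lambda_i(r)z_r/\sqrt{\Lambda_r}.$$

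We have $|(1+u)\exp(-u)|^2\le\exp|u|^2$ for $u\in\mathbb C$. The Hermitian form $\sum_i|u_i|^2$ has eigenvalues $\beta_j\ge0$ with
$$\sum_j\beta_j=\sum_{i,r}\lambda_i(r)^2/\Lambda_r\le s.$$
Hence
$$\sum_k\frac{Q(k)^2}{\Pi(k)}\le\mathbb E\exp\Big(\sum_i|u_i|^2\Big)=\prod_j\frac1{1-\beta_j}\le\frac1{1-s}.$$
Cauchy–Schwarz completes the proof. ∎

**Proof of Theorem C.** The standing assumptions hold. By Proposition 8, we may choose the reference measure $m=\nu$ so that $f_h\to1$ a.e. and in $L^1$. By Corollary 2(b), $\mathcal A$ is symmetric. Proposition 5 and (1) now give statements 1–3.

Replace $\mu_h$ by $Z_h^{-1}w_h\nu$. Put $\xi_h=-\log w_h$ and $\mathcal T=\mathcal T(\xi)$. Corollary 2(b) gives $\mathcal A\subset\mathcal T$.

*We show that $\mathcal T\subset\mathcal A$.* Fix $g\in G$. By statement 3, the series $\sum_h(\log Z_h-\log Z_{gh})$ converges absolutely. It telescopes to $0$ on each $\langle g\rangle$-orbit, since $Z_h\to1$. Thus
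$$\log\omega(g,x)=\sum_h\big(\xi_h(x_h)-\xi_{gh}(x_h)\big).$$
By statement 3 and Borel–Cantelli, only finitely many terms are nonzero for a.e. $x$.

Let $F\in\mathcal T$, and write $F_B$ for the function in (3). Once $g^{-1}B$ contains the indices of all the nonzero terms,
$$F_B(g(x,t))=H_B\Big(t+\sum_{h\in g^{-1}B}\xi_h(x_h)\Big).$$
The right side equals $F_B(x,t)$ outside an event of probability at most
$$\sum_{h\in B\triangle g^{-1}B}\mu_h(w_h\neq1).$$
Since $\mu_h(w_h\ne1)\to0$, we can choose $B\uparrow G$ so that this bound tends to $0$. To do so, let $B$ meet finitely many $\langle g\rangle$-orbits, containing each finite one entirely and a sufficiently long segment of each infinite one. As $F_B\to F$ a.e., we conclude that $F\circ g=F$. Therefore $\mathcal A=\mathcal T$.

*We show that $\mathcal T$ is the stated Poisson flow.* For finite $B$, put $R_B(y)=\{w_h(y):h\notin B\}\setminus\{1\}$. Define a measure on $Y=X_0\times(0,\infty)$ by
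$$\zeta_B=\int\sum_{r\in R_B(y)}r\,\delta_{(y,r)}\,d\nu(y).$$
For $r\in R_B(y)$, the set $\{h:w_h(y)=r\}$ is finite and nonempty, so it has a boundary edge. Hence $\sum_{r\in R_B(y)}r\le J(y)$, with $J$ as in (7). By statement 2, $R_B(y)$ is empty for large $B$. Dominated convergence gives $\zeta_B(Y)\to0$.

Choose $B_n\uparrow G$ with $2\zeta_{B_n}(Y)\le4^{-n}$. To each $h$, attach the point $(x_h,w_h(x_h))$ if $w_h(x_h)\ne1$, and no point otherwise. For $h\notin B_n$, this point process has intensity at most $2\zeta_{B_n}$.

Apply Lemma 9 to the block $B_{n+1}\setminus B_n$, and sum $-\log r$ over the points $(y,r)$. It follows that the law of $\sum_{h\in B_{n+1}\setminus B_n}\xi_h(x_h)$ is within $2^{1-n}$ in total variation of
$$\mathcal E\Big(\sum_{h\in B_{n+1}\setminus B_n}\eta_h\Big).$$
These errors are summable. So $\mathcal T$ is the tail boundary flow of $(\mathcal E(\eta_h))_h$. ∎

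**Proof of Theorem A.** The trivial flow is almost periodic, and hence Poisson [BV2]. Every other associated flow is Poisson by Theorem C. The converse is [BV2, Theorem B]. ∎

**Proof of Theorem B.** Suppose the action is not of type III$_1$. Since $X_0$ is finite, statement 2 of Theorem C gives $w_h=1$ a.e. for all but finitely many $h$. Hence $\mu\sim\nu^G$. ∎

## 8. Proof of Theorem D

**Lemma 10.** *Let $\mathbb R\curvearrowright\Omega$ be the tail boundary flow of $(\mathcal E(\eta_n))$, and put $\eta=\sum_n\eta_n$.*

*(a) Suppose $\eta(D)=\infty$. For every measurable $A\subset\Omega$ and every absolutely continuous probability measure $\alpha$ on $\Omega$,*
$$\alpha(A)\le\sup_{b\in D}\alpha\{z:b\cdot z\in A\}.$$

*(b) If $\eta\{|b|\ge1\}<\infty$, then the flow has a nonzero period or is the translation flow on $\mathbb R$.*

*Proof.* Realize each step as the sum of the points of a Poisson process.

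(a) Lift $\alpha$ to the path space. Approximate its density in $L^1$ by a density that depends only on the starting point and the first $N$ steps. Choose $N'$ so that $\eta'=\sum_{N<n\le N'}\eta_n|_D$ has large mass $M$.

Add an independent point of law $\eta'/M$ to the Poisson process of intensity $\eta'$. This multiplies the law of that process by (number of points)$/M$, which is within $M^{-1/2}$ of $1$ in $L^1$. Adding the point $b$ translates the boundary point by $b$. So $\alpha(A)$ is arbitrarily close to averages of $\alpha\{z:b\cdot z\in A\}$ over $b\in D$.

(b) If $\int_{|b|<1}b^2\,d\eta<\infty$, the suitably centred walk converges, and the flow is the translation flow.

Otherwise, take from arbitrarily late steps a finite submeasure $\eta'$ on $(-1,1)$ with $\int b^2\,d\eta'=1$, and resample the corresponding points. The resulting displacements have variance $2$ and uniformly bounded fourth moments. So their laws have a weak limit different from $\delta_0$. By Lemma 3, the support of this limit consists of periods. ∎

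**The two walks.** We use random integers $0\le N_i\le Q_i$, with deterministic bounds $Q_i\geq1$. The indices are grouped into consecutive finite blocks, and different blocks are independent. Choose positive integers $b_i$ with
$$b_{i+1}>2\sum_{l\le i}Q_lb_l.$$
The $j$-th step of the walk is the sum of $b_iN_i$ over block $j$.

- **Walk I.** Block $j$ has $2\cdot j!$ sites. Throw $j!$ balls independently and uniformly into these sites. Let $N_i$ be the occupation numbers, and $Q_i=j!$.
- **Walk II.** Blocks are single sites. Let $N_i$ be the minimum of $Q_i=i$ and a Poisson variable of mean $1/2$.

In both cases $\mathbb P(N_i\ge1)\le1/2$.

Let $\Sigma_n$ be the support of the sum of the first $n$ steps. Let $A$ be the tail event that the position at time $n$ lies in $[0,1)+\Sigma_n$ for all large $n$. If the starting point is in $[0,1)$, then $A$ is certain.

Now start in $[z,z+1)$ with $z\in\mathbb Z$. If $A$ occurs, then
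$$z=\sum_ic_ib_i,\qquad c_i=N_i'-N_i,\qquad|c_i|\le Q_i,$$
where the sum is over finitely many blocks and $N'$ is a possible configuration of these blocks. By the growth of $(b_i)$, the coefficients $c_i$ are determined by $z$. If some $c_i<0$, then $A$ forces $N_i\ge1$, and so $\mathbb P(A)\le1/2$.

Some $c_i$ is negative whenever $z<0$. For Walk I this holds whenever $z\ne0$, because the $c_i$ sum to zero on each block.

Let $\alpha$ be the law of the boundary point when the starting point is uniform on $[0,1)$. We have shown that
$$\alpha(A)=1,\qquad\alpha\{z:b\cdot z\in A\}\le\tfrac12\quad\text{for }\begin{cases}|b|\ge1&\text{in Walk I},\\ b\le-1&\text{in Walk II}.\end{cases}\tag{10}$$
In particular, neither flow has a nonzero period.

Neither flow is the translation flow. By [BV1, Proposition 2.1], that would require constants $t_j$ with
$$\sum_j\mathbb E\min\big(1,(\text{step}_j-t_j)^2\big)<\infty.$$
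This fails because the steps are integer valued and their largest atoms are bounded away from $1$.

**Proof of (1).** Suppose the flow of Walk I is Poisson. Then (10) and Lemma 10(a) give $\eta\{|b|\ge1\}<\infty$, which contradicts Lemma 10(b).

The $j$-th step of Walk I is a $j!$-th convolution power. So for every $L$, after finitely many steps are discarded, the walk is a sum of $L$ independent copies of one walk. The corresponding ITPFI factor is thus an $L$-th tensor power for every $L$. Hence the flow is infinitely divisible.

**Proof of (2).** The truncations in Walk II are summable in total variation. Its flow is therefore Poisson, with $\eta_i=\frac12\delta_{b_i}$.

In any Poisson representation of this flow, (10) and Lemma 10(a) give $\eta((-\infty,-1])<\infty$. Lemma 10(b) then forces $\eta([1,\infty))=\infty$. So no representation has only negative jumps.

The time-reversed flow is therefore Poisson but not of positive type. By [BV2, Theorems B and 3.9], it is the associated flow of a Bernoulli shift whose crossed product is not ITPFI$_2$. ∎

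## References

[AR] N. Avraham-Re'em, *On absolutely continuous invariant measures and Krieger-type of Markov subshifts*, arXiv:2004.05781.

[BKV] M. Björklund, Z. Kosloff and S. Vaes, *Ergodicity and type of nonsingular Bernoulli actions*, Invent. Math. 224 (2021); arXiv:1901.05723.

[BV1] T. Berendschot and S. Vaes, *Nonsingular Bernoulli actions of arbitrary Krieger type*, Anal. PDE 15 (2022); arXiv:2005.06309.

[BV2] T. Berendschot and S. Vaes, *Bernoulli actions of type III$_0$ with prescribed associated flow*, arXiv:2106.02471.

[CG] J. Cheeger and M. Gromov, *$L_2$-cohomology and group cohomology*, Topology 25 (1986).

[CW] A. Connes and E. J. Woods, *Hyperfinite von Neumann algebras and Poisson boundaries of time dependent random walks*, Pacific J. Math. 137 (1989).

[KS] Z. Kosloff and T. Soo, *The orbital equivalence of Bernoulli actions and their Sinai factors*, arXiv:2005.02812.

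[R] B. Roos, *On the rate of multivariate Poisson convergence*, J. Multivariate Anal. 69 (1999).

[VSC] N. Varopoulos, L. Saloff-Coste and T. Coulhon, *Analysis and Geometry on Groups*, Cambridge University Press, 1992.

[VW] S. Vaes and J. Wahl, *Bernoulli actions of type III$_1$ and $L^2$-cohomology*, Geom. Funct. Anal. 28 (2018).
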